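\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spp}{\operatorname{supp}}
\newcommand{\LL}{\operatorname{LL}}
\newcommand{\rf}{\operatorname{ref}}

\title[Nonuniqueness from $C^1$ data]{Nonuniqueness for the 3D incompressible Euler equation with $C^1$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Euler equation on $\R^3$. We show that every smooth compactly supported velocity field has arbitrarily $C^1$-small, compactly supported perturbations from which uncountably many bounded, energy conserving weak solutions branch off at time zero. For these data no admissible weak solution is log-Lipschitz, or has bounded vorticity, on any initial time interval. The data belong to $B^1_{\infty,q}$ for every $q>1$. Such branching is impossible for $q=1$, for $C^m$ data with $m\ge2$, and in two dimensions. The proof uses nested Kelvin waves to create a shear much larger than the logarithm of its frequency, and a Reynolds stress which is paid for by the energy it draws from this shear.
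\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the Euler equation in dimension $d=2,3$:
\begin{equation}\label{euler}
\begin{cases}
\partial_t u+(u\cdot\nabla)u+\nabla p=0,\quad (t,x)\in[0,T]\times\R^d,\\
\dv u=0,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
All velocity fields below are divergence-free. A \emph{weak solution} is a weakly continuous map $u:[0,T]\to L^2(\R^d)$ which satisfies \eqref{euler} in the sense of distributions. It is \emph{admissible} if $\|u(t)\|_2\le\|u_0\|_2$ for all $t$.

Finite energy data in $C^{1,\alpha}$, $0<\alpha<1$, have a local Lipschitz solution \cite{MB}. By Pak and Park \cite{PP}, so do data in the Besov space $B^1_{\infty,1}\subset C^1$. As long as such a solution exists, it is the only admissible one. This is the weak-strong uniqueness principle \cite{Li,DS}.

At integer regularity the local theory fails. Bourgain and Li \cite{BL2}, continuing their work \cite{BL1} on critical Sobolev spaces, proved the following.

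\medskip
\noindent\textbf{Theorem \cite{BL2}.} Let $d=2,3$ and let $m\ge1$ be an integer. Any $u^{(g)}\in C_c^\infty(\R^d)$ has arbitrarily $C^m$-small perturbations for which the solution satisfies $\operatorname{ess\,sup}_{0<t<t_0}\|u(t)\|_{C^m}=\infty$ for all small $t_0>0$.
\medskip

In 3D their perturbation has compact support when $u^{(g)}$ is axisymmetric without swirl. Elgindi and Masmoudi \cite{EM} obtained $C^m$ illposedness independently. They also gave a periodic 3D flow, with bounded vorticity but non-Lipschitz initial velocity, whose vorticity becomes unbounded at once. Recent results include continuous loss of supercritical Sobolev regularity \cite{JMO}, illposedness in Lorentz spaces \cite{BaCh}, and illposedness of the 2D equation in $B^1_{\infty,q}$, $1<q<\infty$ \cite{SK}. These are all statements about the growth of a norm. The solutions in \cite{BL2} have bounded or almost bounded vorticity, and they are unique in their class.

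Failure of uniqueness is a stronger form of illposedness, and it has been obtained for rougher data. De Lellis and Sz\'ekelyhidi \cite{DS} found bounded data with infinitely many admissible solutions. Such data are dense in $L^2$ \cite{SW}, and they can be taken in $C^\beta$, $\beta<1/3$, with solutions in the same class \cite{DRS}. Mengual \cite{Me} treated planar power-law vortices. Cheskidov, Zeng and Zhang \cite{CZZ} treated large classes of data in $C^{1-\kappa}(\mathbb T^d)$ and $W^{1,p}(\mathbb T^d)$, for any $0<\kappa<1$ and $2<p<\infty$. Coiculescu \cite{Co} constructed two planar solutions with the same initial vorticity, which lies in every $L^p$, $p<\infty$. These results stop short of Lipschitz data, and in 2D they must, by Yudovich's theory \cite{Yu}. To our knowledge it was not known whether uniqueness can fail instantaneously in 3D for Lipschitz data. We show that it can.

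\medskip
\noindent\textbf{Theorem.} Let $d=2,3$ and let $m\ge1$ be an integer. Compactly supported $C^m$ data whose admissible solutions branch at $t=0$ exist if and only if $d=3$ and $m=1$. In that case they are dense.
\medskip

To state this precisely, put
\[
\|u\|_{\LL}=\sup_{0<|h|\le1/2}\frac{\|u(\cdot+h)-u\|_\infty}{|h|\log(1/|h|)},
\]
and recall that $\|u\|_{\LL}\lesssim\|u\|_2+\|\curl u\|_\infty$.

\begin{thm}[3D $C^1$ case: nonuniqueness]\label{thm1}
Let $u^{(g)}\in C_c^\infty(\R^3)$, $x_*\notin\spp u^{(g)}$ and $\epsilon>0$. There are a perturbation $u^{(p)}$ and a time $T>0$ such that the following hold for $u_0=u^{(g)}+u^{(p)}$.
\begin{enumerate}
\item $u^{(p)}\in C^1_c(B(x_*,\epsilon))$ is smooth away from $x_*$, belongs to $B^1_{\infty,q}$ for every $q>1$, and satisfies
\[
\|u^{(p)}\|_{C^1}+\|u^{(p)}\|_{B^1_{\infty,1+\epsilon}}<\epsilon.
\]
\item Problem \eqref{euler} has uncountably many weak solutions
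\[
u\in L^\infty([0,T]\times\R^3)\cap C([0,T];L^2)
\]
with $\|u(t)\|_2=\|u_0\|_2$ for every $t$. Any two of them differ at every $t\in(0,T]$.
\item For every $t_0>0$, every admissible weak solution on $[0,t_0]$ satisfies
\[
\int_0^{t_0}\|u(t)\|_{\LL}\,dt=\int_0^{t_0}\|\curl u(t)\|_\infty\,dt=\infty.
\]
\end{enumerate}
\end{thm}

Part (3) strengthens the conclusion of \cite{BL2} for $d=3$, $m=1$, with compact support and with no symmetry assumption. It follows from part (2) and the next theorem, which is a variant of the classical uniqueness arguments.

\begin{thm}[The remaining cases: uniqueness]\label{thm2}
Let $d=2,3$ and $u_0\in H^1(\R^d)$. If some admissible weak solution $U$ satisfies $\int_0^T\|U\|_{\LL}\,dt<\infty$, then all admissible weak solutions agree with $U$ on an interval $[0,T_1]$, $T_1>0$. In particular, for compactly supported $u_0$ the admissible solution is unique
\begin{enumerate}
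\item for all time, if $d=2$ and $u_0\in C^1$;
\item for a short time, if $d=3$ and $u_0\in B^1_{\infty,1}$, for instance if $u_0\in C^m$ with $m\ge2$.
\end{enumerate}
\end{thm}

\begin{rem}
Thus the dimension, the integer $m$ and the range $q>1$ in Theorem \ref{thm1} are all sharp. On the other hand, the solutions in part (2) come from convex integration. We do not prove that they are continuous, or that they satisfy the local energy inequality. The time $T$ depends on $\epsilon$.
\end{rem}

Here is an outline of the proof.

\underline{The mechanism of nonuniqueness}. By \cite{DS} it is enough to solve
\begin{equation}\label{ER}
\partial_tv+\dv(v\otimes v+R)+\nabla p=0,\qquad\dv v=0,
\end{equation}
with $v(0)=u_0$ and a symmetric stress $R$, in such a way that the energy deficit $\mathcal E(t)=\|u_0\|_2^2-\|v(t)\|_2^2$ exceeds $4\|R(t)\|_1$ for $t>0$. This competition between deficit and stress is also central in \cite{CZZ}; see further \cite{DW}.

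Heuristically, a stress of size $\mathcal E$ placed in a strain of size $a(t)$ gives $\mathcal E'\sim a\mathcal E$. A structure of diameter $\ell$ can supply only a power of $\ell$ in energy. To bring $\mathcal E$ up from zero we therefore use a sequence of patches of diameters $\ell_n$, acting in time intervals $[\tau_{n+1},\tau_n]$, and we need
\[
\int_{\tau_{n+1}}^{\tau_n}a\,dt\gg\log(1/\ell_{n+1}).
\]
Bounded vorticity gives only $a\lesssim\log(1/\ell)$. So we need strong vortex stretching, starting from data which are small in $C^1$.

\texttt{Step 1}: Wave packets. To leading order, a small oscillating packet adds a rank one matrix to the velocity gradient along a trajectory. It is given by the Kelvin wave equations \cite{CC,LH}. We justify this for $K\log\lambda$ turnover times, where $\lambda$ is the frequency and $K$ is arbitrary. The method is a high order expansion of a standard type, cf.\ \cite{Gr,CGM}.

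\texttt{Step 2}: Large Lagrangian deformation. We nest at most $17^n$ planar waves whose gradients almost cancel at $t=0$. They produce a deformation of at least $e^{n^2}$ by the time $\tau_n=e^{-\sqrt n}$. Nested layers also underlie the blowup constructions \cite{CMZ,ABC} and the one by OpenAI explained in \cite{Zh}. We use none of those results.

\texttt{Step 3}: Extraction of energy. One more packet, with velocity normal to the plane, is turned into a strong shear by this deformation. Using a deformation to amplify a finer perturbation is the scheme of \cite{BL1}. Using a normal component for this purpose is as in the example of \cite{EM}, which is built on \cite{BC}. We then damp this packet to zero by an explicit stress.

\texttt{Step 4}: Patching. As in \cite{BL2}, each patch of vorticity sees the others as a smooth external field. Once a patch has been used we remove it, and the cost is paid by the next larger patch.

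\section{Notation and Preliminaries}

We write $(Du)_{ij}=\partial_ju_i$, $(b\otimes\xi)_{ij}=b_i\xi_j$ and $H^\infty=\bigcap_sH^s(\R^3)$. The norm $|M|$ of a matrix is its operator norm. The notation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means $X\lesssim Y\lesssim X$. We fix $\chi\in C_c^\infty(B(0,1))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1/2)$. The $B^1_{\infty,q}$ norm of $u$ is the $\ell^q$ norm of $(2^j\|\Delta_ju\|_\infty)_{j\ge-1}$, where the $\Delta_j$ are the inhomogeneous Littlewood--Paley projections.

\subsection{The subsolution criterion}

\begin{thm}[De Lellis--Sz\'ekelyhidi]\label{DLS}
Let $v$ and the symmetric matrix field $R$ be smooth and solve \eqref{ER} on $(0,T)\times\R^3$, with $v\in C([0,T];L^2)$. Let $e\in C([0,T]\times\R^3)\cap C([0,T];L^1)$ satisfy $e>|v|^2+4|R|$ on $(0,T)\times\R^3$. Then \eqref{euler} has a weak solution $u$ with $u(0)=v(0)$ and $|u(t,x)|^2=e(t,x)$ for every $t\in(0,T)$ and a.e.\ $x$.
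\end{thm}

This is the whole space form of \cite[Proposition 2]{DS}; see also \cite[Section 3.1]{SW}. The hypothesis there is $e>3\lambda_{\max}(v\otimes v-\mathsf u)$, where $\mathsf u$ is the trace-free part of $v\otimes v+R$. The right side equals $|v|^2+\operatorname{tr}R-3\lambda_{\min}(R)$, which is at most $|v|^2+4|R|$.

\subsection{The Euler equation in an external field}
Given a divergence-free field $U$ and a force $f$, consider
\begin{equation}\label{ext}
\partial_tW+((U+W)\cdot\nabla)W+(DU)^TW+\nabla p=f,\qquad\dv W=0.
\end{equation}
With $\omega=\curl W$ and a different pressure, this reads
\begin{equation}\label{ext2}
\partial_tW+\omega\times(U+W)+\nabla p=f.
\end{equation}
So only the values of $U$ on $\spp\omega$ matter. The vorticity is transported and stretched by $U+W$, with source $\curl f$. For $H^\infty$ data and coefficients, the energy method \cite{MB} gives a unique local solution, and for integers $s\ge3$,
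\begin{equation}\label{Hs}
\frac d{dt}\|W\|_{H^s}\le C_s\big(\|DW\|_\infty+\|U\|_{C^{s+1}}\big)\|W\|_{H^s}+\|f\|_{H^s}.
\end{equation}
The solution continues as long as $\int\|DW\|_\infty\,dt$ is finite.

\subsection{Writing a vortex as a stress}

\begin{lem}\label{stress}
Fix balls $B'\subset B(0,\rho)$. There are linear maps $\mathcal G$ and $\mathcal R$, defined on fields $W\in H^\infty$ with $\spp\curl W\subset B(0,\rho)$, such that
\[
W=\mathcal GW+\dv\mathcal RW+\nabla q
\]
for some $q$. The field $\mathcal GW$ lies in a fixed six-dimensional subspace of $C_c^\infty(B')$, and its coefficients are moments of $\curl W$. The matrix field $\mathcal RW\in C_c^\infty(B(0,3\rho))$ is symmetric. Moreover
\[
\|\mathcal GW\|_{H^s}+\|\mathcal RW\|_\infty\lesssim_s\|W\|_\infty,\qquad
\|\mathcal RW\|_{H^s}\lesssim_s\|W\|_{H^{s+2}(B(0,3\rho))}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{stress}]
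Outside $B(0,\rho)$ write $W=\nabla q_0$, with $q_0(2\rho e_1)=0$. The field
\[
\widetilde W=W-\nabla\big((1-\chi(x/3\rho))q_0\big)
\]
is supported in $B(0,3\rho)$, and $\|\widetilde W\|_\infty\lesssim\|W\|_\infty$. Let $K_1,\dots,K_6$ be a basis of the infinitesimal rigid motions. Choose $g_a\in C_c^\infty(B')$ with $\int g_a\cdot K_b=\delta_{ab}$, and set $\mathcal GW=\sum_a(\int\widetilde W\cdot K_a)g_a$. The coefficients are moments of $\curl W$, since each $K_a$ is the curl of a polynomial.

Bogovski\u\i's operator is a right inverse of the divergence on mean zero functions in a ball. It preserves $C_c^\infty$ and maps $W_0^{k,p}$ to $W_0^{k+1,p}$ for $1<p<\infty$ \cite[Section III.3]{Ga}. Use it to solve $\partial_jT_{ij}=(\widetilde W-\mathcal GW)_i$. Orthogonality to rotations gives $\int(T_{ij}-T_{ji})=0$. Use it again to solve $2\partial_kS_{ijk}=T_{ij}-T_{ji}$ with $S_{ijk}=-S_{jik}$. Put
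\[
(\mathcal RW)_{ij}=T_{ij}+\partial_k(S_{ikj}+S_{jki}-S_{ijk}).
\]
This is symmetric. It has the same divergence as $T$, because the bracket is antisymmetric in $j,k$. The bounds follow, using $W^{1,4}\subset L^\infty$.
\end{proof}

\section{Estimate of a single wave packet}

Let $M(t)$ be a trace-free $3\times3$ matrix. A \emph{Kelvin wave over $M$} is a solution of
\begin{equation}\label{kelvin}
\xi'=-M^T\xi,\qquad b'=-Mb+2\frac{\xi\cdot Mb}{|\xi|^2}\,\xi,
\end{equation}
whose initial values satisfy $|\xi_0|=1$ and $b_0\perp\xi_0$. Then $b\perp\xi$ for all $t$, and the logarithmic derivatives of $|\xi|$ and $|b|$ are bounded by $|M|$. The associated initial packet of frequency $\lambda$ is
\begin{equation}\label{packet}
w_0(x)=\lambda^{-2}\curl\big(\chi(x)\cos(\lambda\xi_0\cdot x)\,\xi_0\times b_0\big).
\end{equation}
Given a curve $X(t)$ with $X(0)=0$ and a damping factor $\alpha(t)$, let $\Phi'=M\Phi$, $\Phi(0)=\operatorname{Id}$, and set
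\begin{equation}\label{Rdef}
\begin{gathered}
y=\Phi^{-1}(x-X),\qquad\theta=\lambda\xi_0\cdot y=\lambda\xi\cdot(x-X),\\
R=\lambda^{-2}\alpha'\chi(y)\frac{b\otimes\xi+\xi\otimes b}{|\xi|^2}\cos\theta.
\end{gathered}
\end{equation}

\begin{lem}[Wave packet]\label{wkb}
For each $K\ge1$ there are an integer $s_K$ and a constant $C_K$ with the following property. Let $L\ge1$, $t_1\le1$ and $\lambda\ge e^{C_KL}$. Assume on $[0,t_1]$:
\begin{enumerate}
\item[(a)] The divergence-free field $\bar u$ and the matrix field $B$ lie in $C_tH^\infty$, and $\|D\bar u\|_{C^{s_K}}+\|B\|_{C^{s_K}}\le L$.
\item[(b)] $X$ is continuous, $X'$ and $M$ are piecewise continuous, and $|M|\le L$. On the ball $B(X(t),e^L)$ we have $B=D\bar u$ and
\[
\|\bar u-X'-M(x-X)\|_{C^{s_K}}\le\lambda^{-2}.
\]
\item[(c)] $|b_0|\le1$, and $\alpha$ is smooth with $0\le\alpha\le\alpha(0)=1$, $|\alpha'|\le e^{2L}$ and
\[
\int_0^{t_1}\alpha|b||\xi|\,dt\le K\log\lambda.
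\]
\end{enumerate}
Then the problem
\begin{equation}\label{pert}
\partial_tw+((\bar u+w)\cdot\nabla)w+Bw+\nabla p=-\dv R,\quad\dv w=0,\quad w(0)=w_0,
\end{equation}
has a solution in $C([0,t_1];H^\infty)$, and
\begin{equation}\label{wkbest}
\|\lambda w-\alpha\chi(y)\,b\sin\theta\|_{L^2\cap L^\infty}
+\|Dw-\alpha\chi(y)\,b\otimes\xi\cos\theta\|_{L^2\cap L^\infty}\le\lambda^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{wkb}]
Let $N$ be a large integer, to be chosen in terms of $K$. Put
\[
D_0=\partial_t+(X'+M(x-X))\cdot\nabla,\qquad V=\lambda^2\big(\bar u-X'-M(x-X)\big).
\]
Then $D_0y=0$. A \emph{profile} is a trigonometric polynomial in $\theta$ of mean zero whose coefficients are functions of $(t,x)$ supported in $\{y\in\spp\chi\}$. This set lies in $B(X,e^L)$.

\texttt{Step 1}: The expansion. For profiles $A_j\perp\xi$ set $\Psi_j=-|\xi|^{-2}\xi\times\partial_\theta^{-1}A_j$, so that $\xi\times\partial_\theta\Psi_j=A_j$. With divergence-free fields $m_j(t,x)$, define
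\[
w^a=\sum_{j=2}^N\lambda^{-j}m_j+\curl\sum_{j=1}^N\lambda^{-j-1}\Psi_j(t,x,\theta(t,x))=\sum_{j=1}^{N+1}\lambda^{-j}w_j.
\]
This field is exactly divergence-free. From now on, derivatives of profiles in $t$ and $x$ are taken at fixed $\theta$, and undefined terms are zero. We have
\[
w_j=m_j+O_j,\qquad O_j=A_j+\curl\Psi_{j-1},\qquad\dv w_j+\xi\cdot\partial_\theta w_{j+1}=0.
\]
Take the pressure $\sum_{j=2}^N\lambda^{-j}q_j(t,x)+\sum_{j=2}^{N+1}\lambda^{-j}P_j$, where the $P_j$ are profiles. The force is $-\dv R=\lambda^{-1}f_1+\lambda^{-2}f_2$, where $f_1=\alpha'\chi(y)b\sin\theta$ and $f_2$ is a profile.

Insert all this into \eqref{pert} and collect the coefficient of $\lambda^{-j}$. Its $\theta$-average $\langle\cdot\rangle$ vanishes if
\begin{equation}\label{mean}
(\partial_t+\bar u\cdot\nabla+B)m_j+\nabla q_j=-\dv\sum_{i+l=j}\langle w_i\otimes w_l\rangle.
\end{equation}
Its mean zero part $[\cdot]^\circ$ vanishes if
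\begin{equation}\label{osc}
(D_0+M)A_j+\xi\,\partial_\theta P_{j+1}=G_j,
\end{equation}
where
\begin{align*}
G_j={}&f_j-\nabla P_j-(D_0+M)\curl\Psi_{j-1}-(V\cdot\xi)\partial_\theta O_{j-1}-(V\cdot\nabla+DV)O_{j-2}\\
&-\Big[\sum_{i+l=j}(w_i\cdot\nabla)w_l+\sum_{i+l=j+1}(w_i\cdot\xi)\partial_\theta O_l\Big]^\circ.
\end{align*}
The right side of \eqref{mean} involves only indices below $j$. Since $w_1\cdot\xi=0$ and $w_j\cdot\xi=(m_j+\curl\Psi_{j-1})\cdot\xi$, the profile $G_j$ does not involve $A_j$.

So for $j=1,\dots,N$ we first solve the linear equation \eqref{mean} with $m_j(0)=0$. We then set
\[
\partial_\theta P_{j+1}=|\xi|^{-2}\xi\cdot(G_j-2MA_j).
\]
This turns \eqref{osc} into a linear ODE at fixed $y$ which preserves $A_j\cdot\xi=0$. Take $A_1(0)=\chi b_0\sin\theta$ and $A_j(0)=0$ for $j\ge2$. Then $w^a(0)=w_0$, and \eqref{kelvin} gives $A_1=\alpha\chi(y)b\sin\theta$.

Each of these finitely many steps loses finitely many derivatives. By (a), (b) and Gronwall's inequality, it also loses at most a factor $e^{C_NL}$. Hence, if $s_K$ is large in terms of $N$, all the coefficients constructed are bounded by $e^{C_NL}$ in $H^{10}$. The residual $\mathcal F$ of $w^a$ in \eqref{pert} contains only powers $\lambda^{-j}$ with $j>N$. Thus
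\[
\|\mathcal F\|_{H^3}\le e^{C_NL}\lambda^{2-N}.
\]
If $C_K$ is large, then $w^a$ satisfies \eqref{wkbest} with right side $\lambda^{-2/3}$, and $\|Dw^a\|_{C^3}\le\lambda^{7/2}$.

\texttt{Step 2}: The remainder. The difference $z=w-w^a$ solves
\[
\partial_tz+((\bar u+w^a+z)\cdot\nabla)z+(B+Dw^a)z+\nabla\pi=-\mathcal F,\qquad z(0)=0.
\]
As long as $\|z\|_{H^3}\le1$, we have for $s=0,1,2,3$
\[
\frac d{dt}\|z\|_{H^s}\le C(L+\alpha|b||\xi|)\|z\|_{H^s}+\lambda^4\|z\|_{H^{s-1}}+\|\mathcal F\|_{H^3}.
\]
Here $C$ is absolute, and the middle term is absent for $s=0$. Integrating successively in $s$ and using (c), we obtain
\[
\|z\|_{H^3}\le e^{C_NL}\lambda^{14+CK-N}.
\]
Take $N\ge17+CK$ and then $C_K$ large. Then $\|z\|_{H^3}\le\lambda^{-2}$. So $w$ exists up to time $t_1$, and \eqref{wkbest} follows.
\end{proof}

\section{The main argument for large Lagrangian deformation}

This section is about ordinary differential equations only. A \emph{planar wave of amplitude $c\in\R$} is a Kelvin wave with $\xi_0\perp e_3$ and $b_0=c\,e_3\times\xi_0$. Given $M_0(t)$ and a list of such initial values with amplitudes $c_1,c_2,\dots$, define
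\begin{equation}\label{model}
M_i=M_{i-1}+b_i\otimes\xi_i,
\end{equation}
where $(\xi_i,b_i)$ is the Kelvin wave over $M_{i-1}$ with the $i$-th initial value.

\begin{lem}[Planar structure]\label{planar}
Let $M_0$ be continuous, symmetric and trace-free. Let $f'=M_0f$, $f(0)=e_3$. Then for every $i$,
\[
f'=M_if,\qquad b_i=c_i|\xi_i|^{-2}f\times\xi_i,\qquad|b_i||\xi_i|=|c_i||f|.
\]
Every Kelvin wave over $M_i$ with $\xi_0\perp e_3$ satisfies
\begin{equation}\label{cons}
\xi\perp f,\qquad(b\cdot f)'=0,\qquad(\xi\times b)'=M_i(\xi\times b).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{planar}]
Define $\omega_M$ by $(M-M^T)x=\omega_M\times x$, so that $\omega_{b\otimes\xi}=\xi\times b$. Suppose that $f'=Mf$ and $\omega_M\parallel f$, as is the case for $M=M_0$. For a wave over $M$ with $\xi_0\perp e_3$ we get $\xi\cdot f=0$, and then $(b\cdot f)'=b\cdot(\omega_M\times f)=0$. Since $M$ is trace-free,
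\[
M(\xi\times b)=-(M^T\xi)\times b-\xi\times M^Tb.
\]
Therefore
\[
(\xi\times b)'=M(\xi\times b)-\xi\times(\omega_M\times b)=M(\xi\times b).
\]
For a planar wave this gives $\xi\times b=cf$. As $(b\otimes\xi)f=0$, the matrix $M+b\otimes\xi$ satisfies the same two assumptions. The lemma follows by induction.
\end{proof}

Put $\mu=|f|$. Let $E_1,E_2$ be the orthonormal frame of $f^\perp$ given by $E_a(0)=e_a$ and $E_a'=-\mu^{-2}(E_a\cdot f')f$. Write a solution $\xi\perp f$ of $\xi'=-M_i^T\xi$ as $\zeta=\xi\cdot E_1+\mathrm i\,\xi\cdot E_2$, and put $z=\zeta/\bar\zeta$. Then
\begin{equation}\label{zeq}
\zeta'=(\nu+\mathrm i\varpi)\zeta+\beta\bar\zeta,\qquad z'=2\mathrm i\varpi z+\beta-\bar\beta z^2,
\end{equation}
with real $\nu(t),\varpi(t)$ and complex $\beta(t)$ determined by $M_i$. For $M_0$ we have $\varpi=0$ and $|\nu|+|\beta|\le|M_0|$. By Lemma \ref{planar}, adding a planar wave with amplitude $c$ and direction $z(t)$ leaves $\nu$ unchanged and has the effect
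\begin{equation}\label{add}
\varpi\mapsto\varpi+\frac{c\mu}2,\qquad\beta\mapsto\beta+\frac{c\mu z}{2\mathrm i}.
\end{equation}
If $\delta\beta$ is the total change of $\beta$ from $M_0$ to $M_i$, then $|M_i-M_0|\le|\varpi|+|\delta\beta|$, and the symmetric part of $M_i-M_0$ has norm $|\delta\beta|$.

From now on
\[
\tau_n=e^{-\sqrt n}.
\]

\begin{prop}[Large deformation]\label{deform}
Let $n$ be large and $\tau=\tau_n$. Let $M_0$ be continuous, symmetric and trace-free, with $|M_0|\le\tau^{1/2}$ on $[0,\tau]$. There is a list of $I\le17^n$ planar waves such that:
\begin{enumerate}
\item $|c_1|=|c_2|=\tau^{1/4}$, $|c_i|\le2^{-n}$ for $i\ge3$, and $\sum|c_i|\le\tau^{-2}$;
\item $|M_i(0)-M_0(0)|\lesssim\tau^{1/4}$ for all $i$;
\item the Kelvin wave over $M_I$ with $\xi_0=e_1$ and $b_0=e_3$ satisfies $|b|\sim1$ on $[0,\tau]$, and
\[
e^{n^{3/2}/4}\sup_{0\le t\le\tau_{n+1}}|b||\xi|\le\int_0^\tau|b||\xi|\,dt\le e^{3n^2}.
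\]
\end{enumerate}
All implicit constants are absolute.
\end{prop}

The waves will be added in blocks. The next lemma constructs one block.

\begin{lem}\label{block}
In the setting of Proposition \ref{deform}, let $h=4^{-n}$. Let $s>0$ be continuous on $[0,\tau]$, put $\sigma(t)=\int_0^ts$, and assume $Y:=\sigma(\tau)\le2n^2$. Suppose that the current matrix has $\varpi=0$ and $|\beta-s|\le\eta s$, with $\eta$ less than a small absolute constant. Put $\eta'=\eta\min(Y,1)$.

Then one can add $O(n^2/h)$ planar waves, with $|c_i|\lesssim h$ and $\sum|c_i|\lesssim hn^4$, so that afterwards $\varpi=0$ and
\begin{gather}
|\beta^{\rm new}-\beta-h\sigma|\le h(\eta+C\eta'+C\tau)\sigma+h2^{-n},\label{block1}\\
|\beta^{\rm new}(0)-\beta(0)|\le h2^{-n}.\label{block2}
\end{gather}
\end{lem}

It is important that the coefficient of $\eta$ in \eqref{block1} is exactly one.

\begin{proof}[Proof of Lemma \ref{block}]
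Use $\sigma$ as the time variable. Equation \eqref{zeq} becomes
\begin{equation}\label{zs}
\frac{dz}{d\sigma}=\gamma-\bar\gamma z^2,\qquad\gamma=\beta/s,\quad|\gamma-1|\le\eta.
\end{equation}
Extend it by $\gamma=1$ outside $[0,Y]$. For $y\in\R$ let $z_{y,\pm}$ be the solution with $z(y)=\pm\mathrm i$. Let $z_*$ be the solution on $\sigma\ge0$ with $z(0)=1$; for it we put $y=0$. When $\gamma\equiv1$ these solutions are
\[
z^0_{y,\pm}=\tanh2(\sigma-y)\pm\mathrm i\operatorname{sech}2(\sigma-y),\qquad z_*^0=1.
\]

\texttt{Step 1}: Stability. Let $z$ be one of these solutions, and let $\tilde z$ solve \eqref{zs} with an additional term $g$. We claim that, for small $\delta$,
\begin{equation}\label{stab}
|\tilde z(y)-z(y)|+\sup_\sigma\int e^{-|\sigma-\sigma'|}|g(\sigma')|\,d\sigma'\le\delta
\quad\Longrightarrow\quad|\tilde z-z|\lesssim\delta.
\end{equation}
Indeed $(\tilde z-z)'=-\bar\gamma(z+\tilde z)(\tilde z-z)+g$. While $z$ and $\tilde z$ are close to $z^0$, the real part of $\bar\gamma(z+\tilde z)$ is close to $2\tanh2(\sigma-y)$, or to $2$ in the case of $z_*$. So the propagator in the direction away from $y$ is $O(e^{-|\sigma-\sigma'|})$. A continuity argument proves \eqref{stab} first for $\gamma\equiv1$. Treating $\gamma-1$ as a perturbation, we deduce
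\begin{equation}\label{close}
|z-z^0|\lesssim\eta'.
\end{equation}
The same argument then proves \eqref{stab} in general.

\texttt{Step 2}: A continuous superposition. The difference $\Delta_y=z_{y,+}-z_{y,-}$ solves
\[
\Delta_y'=-\bar\gamma(z_{y,+}+z_{y,-})\Delta_y,\qquad\Delta_y(y)=2\mathrm i.
\]
Use \eqref{close} and the bound $\big|\int_y^\sigma|\gamma-1|\big|\le\eta'(1+|\sigma-y|)$. We find that $\Delta_y$ equals $2\mathrm i\operatorname{sech}2(\sigma-y)$ times $\exp O(\eta'(1+|\sigma-y|))$. Hence
\[
|\Delta_y-2\mathrm i\operatorname{sech}2(\sigma-y)|\lesssim\eta'e^{-|\sigma-y|}.
\]
Define
\[
F_0(\sigma)=\frac2\pi\int_\R y\,\frac{\Delta_y(\sigma)}{2\mathrm i}\,dy.
\]
When $\gamma\equiv1$ we have $F_0(\sigma)=\sigma$, since $\int\operatorname{sech}2x\,dx=\pi/2$. Comparing with this case, and using the equation for $\Delta_y$ to compute the derivative, we get on $[0,Y]$
\begin{equation}\label{F0}
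F_0=\sigma+O(\eta'(1+\sigma)),\qquad F_0'=\bar\gamma\,\big(1+O(\eta'(1+\sigma))\big).
\end{equation}
Write $F_0(0)=r_1+\mathrm ir_2=O(\eta')$, and set
\[
F=F_0-r_1\frac{z_{0,+}-z_{0,-}}{2\mathrm i}-r_2\frac{z_{0,+}+z_{0,-}-2z_*}{2\mathrm i}.
\]
Then $F(0)=0$. The two corrections and their derivatives are $O(\eta')$. Integrate the second estimate in \eqref{F0} when $\sigma\le1$, and use the first when $\sigma\ge1$. This gives
\begin{equation}\label{F}
|F(\sigma)-\sigma|\le(\eta+C\eta')\sigma,\qquad0\le\sigma\le Y.
\end{equation}

\texttt{Step 3}: Discretization. By \eqref{stab}, $z_{y,\pm}(\sigma)$ is Lipschitz in $y$, uniformly in $\sigma$. Replace the integral in $F_0$ by its Riemann sum over $y\in h\mathbb Z$, $|y|\le3n^2$. We obtain
\[
F=\sum_lm_l\frac{z_l}{2\mathrm i}+O(hn^4)\quad\text{on }[0,Y].
\]
There are $O(n^2/h)$ terms, and each $z_l$ is one of the solutions above. The weights are real, with $|m_l|\lesssim1$, $\sum|m_l|\lesssim n^4$ and $\sum m_l=0$.

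Add planar waves of amplitudes $hm_l$, one after another. By \eqref{add}, the coefficients in \eqref{zeq} change by $O(hn^4)$ during this process. This adds to \eqref{zs} a term $g$, supported in $[0,Y]$, with $\int|g|\,d\sigma\lesssim hn^4$. Choose the initial direction of the $l$-th wave so that its direction $\tilde z_l$, which solves the equation current at that stage, agrees with $z_l$ at $\sigma=y$. Then $|\tilde z_l-z_l|\lesssim hn^4$ by \eqref{stab}. At the end $\varpi=0$ and
\[
\beta^{\rm new}=\beta+h\mu\big(F+O(hn^8)\big).
\]
Since $\mu=1+O(\tau)$ and $F(0)=0$, the lemma follows from \eqref{F}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{deform}]
\texttt{Step 1}: The ideal recursion. Let
\[
s_0=\tau^{1/4},\qquad\sigma_j(t)=\int_0^ts_j,\qquad s_{j+1}=s_j+h\sigma_j.
\]
Then $s_j(t)=s_0\sum_i\binom ji(ht)^i/i!$. Let $Y_j=\sigma_j(\tau)$, and let $J$ be the first index with $Y_J\ge n^2$. For $j\ge n$ the term $i=n$ gives $Y_j\ge\tau^{5/4}(jh\tau/n^2)^n/(n+1)$. We also have $Y_{j+1}\le(1+h\tau)Y_j$ and $s_j'\le jhs_j$. Consequently
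\begin{equation}\label{J}
Jh\tau\le4n^2,\qquad n^2\le Y_J\le2n^2,\qquad\tau s_J(\tau)\le\tau s_0+Jh\tau Y_J\le9n^4.
\end{equation}
The coefficients of $t^i$ in $\sigma_j$ and $s_j$ have ratio $i/(h(j+1-i))$, which increases with $i$. Hence $\sigma_j/s_j$ increases with $t$, and
\[
\sup_{[0,\tau]}\frac{h\sigma_j}{s_j}=\delta_j:=\frac{s_{j+1}(\tau)-s_j(\tau)}{s_j(\tau)}\le h\tau.
\]
Since $Y_j\le\tau s_j(\tau)$, comparison with an integral gives
\begin{equation}\label{logn}
\sum_{j<J}\min(Y_j,1)\,\delta_j\lesssim1+\log(1+\tau s_J(\tau))\lesssim\log n.
\end{equation}

\texttt{Step 2}: The list. Start with two waves of amplitudes $\pm s_0$ and initial directions $z(0)=\pm\mathrm i$. Their directions move by $O(\tau)$. So after them $\varpi=0$ and $|\beta-s_0|\le\eta_0s_0$, with $\eta_0\lesssim\tau^{1/4}$.

Now apply Lemma \ref{block} with $s=s_j$, for $j=0,\dots,J-1$. By \eqref{block1}, after $j$ blocks we have $|\beta-s_j|\le\eta_js_j$, where
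\[
\eta_{j+1}\le\eta_j\big(1+C\min(Y_j,1)\delta_j\big)+C\tau\delta_j+h2^{-n}/s_0.
\]
By \eqref{J}, the last two terms sum over $j$ to $O(n^2\tau)$. So \eqref{logn} gives $\eta_j\le n^C\tau^{1/4}\le n^{-2}$, and the lemma applies at every stage.

There are $O(Jn^2/h)=O(n^4\tau^{-1}16^n)$ waves, of total amplitude $O(n^6/\tau)$. This proves (1) and $I\le17^n$. By \eqref{block2},
\[
|M_i(0)-M_0(0)|\lesssim s_0+Jh2^{-n}+hn^4,
\]
which proves (2).

\texttt{Step 3}: The normal wave. Write $s=s_J$ and $\sigma=\sigma_J$, and note that $\eta_J\sigma\le2$. The wave in (3) has $z(0)=1$, so $|z-1|\lesssim\eta_J$ by \eqref{close}. Hence
\[
(\log|\xi|)'=\nu+\operatorname{Re}(\beta\bar z)=(1+O(\eta_J))s+O(1),
\]
and $|\xi|\sim e^\sigma$. By \eqref{cons}, $b\cdot f=1$, so $|b|\gtrsim1$. By \eqref{cons} again, $(\log|\xi\times b|)'\le|\beta|+O(1)$, so $|b||\xi|\lesssim e^\sigma$. Thus $|b|\sim1$ and $|b||\xi|\sim e^\sigma$.

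Finally, \eqref{J} gives $\tau n^{-4}e^{Y_J}\lesssim\int_0^\tau e^\sigma\,dt\le e^{2n^2}$. Since $\sigma$ is convex, for $t\le\tau_{n+1}$ we have
\[
\sigma(t)\le Y_J\,\tau_{n+1}/\tau_n\le Y_J-n^{3/2}/3.
\]
This proves (3).
\end{proof}

\section{Local extraction of energy}

Let $A\ge2000$ be an absolute constant, which will be fixed in Step 3 of the proof below. Put
\[
\ell_n=\exp(-A^n),\qquad K=A^3,\qquad s_*=s_K+10.
\]
Given a point $x_n$, let $B_n=B(x_n,n^{-3})$. Multiples of $B_n$ have the same center. On an interval $[0,t_1]$ with $t_1\le\tau_{n-2}$, let $\mathcal U_n$ be the class of divergence-free fields $U\in C_tH^\infty$ such that
\[
\|U(t)\|_{H^{s_*}}\le2^n,\qquad\curl U=0\text{ on }B_n,\qquad|U|+|DU|\le n\text{ on }B_n.
\]

\begin{prop}[One patch]\label{local}
Let $n$ be large. Let $U^{\rf}\in\mathcal U_n$ be defined and smooth on $[0,\tau_n]\times\R^3$, with $|DU^{\rf}|\le\tau_n^{1/2}$ on $B_n$. Then there are a divergence-free field $w_n\in C_c^\infty(B(x_n,\ell_n))$, a symmetric stress $R_n\in C_c^\infty((\tau_{n+1},\tau_n)\times\frac14B_n)$, and a nondecreasing function $\mathcal E_n(t)\ge0$ such that
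\begin{gather}
\|w_n\|_{C^1}\lesssim\tau_n^{1/4},\qquad\|w_n\|_{B^1_{\infty,q}}\lesssim_q\tau_n^{1/4}\quad(q>1),\label{p1}\\
\|R_n\|_\infty\le\ell_n,\qquad4\|R_n(t)\|_1\le\mathcal E_n(t)+\tfrac12\ell_{n+1}^6,\qquad\mathcal E_n(\tau_n)\ge\ell_n^6.\label{p2}
\end{gather}
Moreover, suppose that $U\in\mathcal U_n$ on $[0,t_1]$ and that
\begin{equation}\label{near}
\|U(t)-U^{\rf}(t)\|_{H^{s_*}}\le\ell_n^2\quad\text{for }t\le\min(t_1,\tau_n).
\end{equation}
Then the solution $W$ of \eqref{ext} with $f=-\dv R_n$ and $W(0)=w_n$ exists on $[0,t_1]$, and it satisfies
\begin{gather}
\spp\curl W\subset\tfrac12B_n,\qquad\|W\|_2\le\ell_n^{5/2},\qquad\|DW\|_2+\|W\|_\infty\le\ell_n,\label{p3}\\
\|DW(t)\|_\infty\le2^n\ \text{ for }t\le\tau_{n+1},\qquad\int_0^{t_1}\|DW\|_\infty\,dt\le2A^{n+2},\label{p4}\\
2\int_0^t\!\!\int R_n:D(U+W)\,dx\,dt'\le-\mathcal E_n(t).\label{p5}
\end{gather}
\end{prop}

\begin{proof}[Proof of Proposition \ref{local}]
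Write $\tau=\tau_n$, $\ell=\ell_n$, and
\[
L=3^n,\qquad k=\exp(60^n),\qquad\kappa=\exp(A^{n-1})=\ell^{-1/A}.
\]
For large $n$ and any fixed $C$ we have
\begin{equation}\label{scales}
\exp(CL17^n)\le k^{1/20},\qquad k^{10\cdot17^n}\le\kappa.
\end{equation}
Working \emph{at scale $r$} means replacing a velocity $u$ by $r^{-1}u(t,x_n+rx)$ and a stress $R$ by $r^{-2}R(t,x_n+rx)$. This preserves the equations, the time variable and the size of velocity gradients.

\texttt{Step 1}: The planar packets. Apply Proposition \ref{deform} to the matrix $DU^{\rf}$ along the trajectory of $x_n$ under $U^{\rf}$. Let $r_i=\ell k^{-10i}$. For $1\le i\le I$, let $w^i$ be the field which at scale $r_i$ is the packet \eqref{packet}, with $\lambda=k$ and the $i$-th initial value of the list.

Now take any $U\in\mathcal U_n$. Let $W^i$ solve \eqref{ext} with $f=0$ and data $w^1+\dots+w^i$, so that $W^0=0$. Let $X_i$ be the trajectory of $x_n$ under $U+W^i$, and put
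\[
\widetilde M_i(t)=D(U+W^i)(t,X_i(t)).
\]
Let $M_i$ be given by \eqref{model}, with the list just chosen and with $M_0=\widetilde M_0$. Lemma \ref{planar} applies, with $|f|\le2$. We claim that $W^i$ exists on $[0,t_1]$ and satisfies
\begin{equation}\label{ind}
\begin{gathered}
\|DW^i\|_\infty\le\sum_{l\le i}(2|c_l|+k^{-1/8}),\qquad|\widetilde M_i-M_i|\le e^{CLi}k^{-1/4},\\
\ell^{-5/2}\|W^i\|_2+\ell^{-3/2}\|DW^i\|_2+\ell^{-1}\|W^i\|_\infty\le\sum_{1\le l\le i}k^{-l}.
\end{gathered}
\end{equation}
In particular $\|DW^i\|_\infty\le3\tau^{-2}$ and $|\widetilde M_i-M_i|\le k^{-1/5}$. Also, particles in $B_n$ have speed at most $n+1$. So the vorticity of $W^i$, and all the trajectories used below, stay within $\ell+O(n\tau)$ of $x_n$.

\texttt{Step 2}: Proof of \eqref{ind}. Assume \eqref{ind} for some $i\ge0$. By \eqref{Hs},
\[
\|W^i(t)\|_{H^s}\le e^Lk^{s-1}r_i^{5/2-s},\qquad3\le s\le s_K+4.
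\]
Let $\lambda\in\{k,\kappa\}$, and work at scale $r_i\lambda^{-10}$. There
\[
\|D^sW^i\|_2\le e^L\lambda^{24-9s}\le e^L\lambda^{-3}
\]
for the same $s$. We use Agmon's inequality $\|g\|_\infty^2\lesssim\|Dg\|_2\|D^2g\|_2$, together with the bound on $U$. At this scale we obtain
\begin{equation}\label{flat}
\|D^2W^i\|_{C^{s_K}}+\|D^2U\|_{C^{s_K}}\le\lambda^{-5/2}.
\end{equation}

Take $\lambda=k$. The difference $w=W^{i+1}-W^i$ solves \eqref{pert} with
\[
\bar u=U+W^i,\qquad B=(DU)^T+DW^i,\qquad\alpha\equiv1.
\]
We have $B=D\bar u$ wherever $\curl U=0$. By \eqref{flat} and Taylor's formula, (a) and (b) of Lemma \ref{wkb} hold with $X=X_i$ and $M=\widetilde M_i$.

Two Kelvin waves with the same initial value, over matrices bounded by $L$, differ by at most $e^{CL}$ times the uniform distance between the matrices. So the wave over $\widetilde M_i$ has $|b||\xi|\le2|c_{i+1}|+k^{-1/6}$, and (c) holds. Now \eqref{wkbest} gives the first and third bounds in \eqref{ind} for $i+1$.

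At $x=X_i(t)$ we have $\theta=0$, so $|w|\le k^{-3/2}$ there. Gronwall's inequality gives $|X_{i+1}-X_i|\le e^Lk^{-3/2}$. Hence $\chi(y)=1$ and $|\theta|\le e^{2L}k^{-1/2}$ at $X_{i+1}(t)$. By \eqref{wkbest} and \eqref{flat},
\[
|\widetilde M_{i+1}-\widetilde M_i-b\otimes\xi|\le k^{-1/4}.
\]
The second bound in \eqref{ind} follows.

\texttt{Step 3}: The normal packet and the stress. Let $W^{\rf}$, $X^{\rf}$, $M^{\rf}$ denote $W^I$, $X_I$, $\widetilde M_I$ for $U=U^{\rf}$. Let $(\xi,b)$ be the Kelvin wave over $M^{\rf}$ with $\xi_0=e_1$ and $b_0=\vartheta e_3$. Put $a=|b||\xi|$, and choose $\vartheta>0$ so that
\[
\int_0^\tau a\,dt=A^{n+2}=K\log\kappa.
\]
By \eqref{ind}, $|b|/\vartheta$ and $|\xi|$ agree with the corresponding quantities in Proposition \ref{deform}(3) up to factors $1+o(1)$. Therefore
\begin{equation}\label{amp}
|b|\sim\vartheta\ \text{ on }[0,\tau],\qquad a\le2^{-n}\ \text{ on }[0,\tau_{n+1}],\qquad e^{-3n^2}\le\vartheta\le2^{-n}.
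\end{equation}

Let $r=r_I\kappa^{-10}$. By \eqref{scales}, $r\ge\ell\kappa^{-11}$. At scale $r$, define $w^{I+1}$ by \eqref{packet} and $R_n$ by \eqref{Rdef}. Here we use this wave, $\lambda=\kappa$, $X=X^{\rf}$, $M=M^{\rf}$ and $\alpha=1-\rho$, with a nondecreasing function $\rho$ to be chosen. Set
\[
w_n=w^1+\dots+w^{I+1},\qquad E=r^5\kappa^{-2}\vartheta^2,\qquad\mathcal E_n=\mathsf c_1E\rho.
\]
The absolute constant $\mathsf c_1>0$ is determined in Step 4, and it does not depend on $A$. Note that $\ell^{11/2}\le E\le\ell^5$.

Since $|b|/|\xi|=|b|^2/a$, in the original variables we have $\|R_n\|_1\lesssim E\rho'/a$. So there is an absolute constant $0<\mathsf c_2\le1/2$ such that the middle inequality in \eqref{p2} holds whenever
\[
0\le\rho'\le\mathsf c_2\,a\,(\rho+\ell_{n+1}^6).
\]
We now fix $A=\max(2000,10/\mathsf c_2)$. Then
\[
\mathsf c_2\int_{\tau_{n+1}}^{\tau}a\,dt>7A^{n+1}>\log(1+\ell_{n+1}^{-6}).
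\]
So we can choose $g\in C_c^\infty(\tau_{n+1},\tau)$ with $0\le g\le\mathsf c_2a$ and $\int g=\log(1+\ell_{n+1}^{-6})$. Put
\[
\rho(t)=\ell_{n+1}^6\Big(\exp\int_0^tg-1\Big).
\]
This function increases from $0$ to $1$ inside $(\tau_{n+1},\tau)$, and $\rho'\le a\le e^{2L}$. The support property of $R_n$ and all of \eqref{p2} follow.

\texttt{Step 4}: The solution. Let $U$ satisfy \eqref{near}. For $t\le\min(t_1,\tau)$, the $L^2$ estimate for the difference of two solutions of \eqref{ext} gives
\[
\|W^I-W^{\rf}\|_2\le e^{CL}\ell^2\sup_t\|W^{\rf}\|_{H^1}\le e^{CL}\ell^{7/2}.
\]
At scale $r$ this norm is at most $e^{CL}\ell\kappa^{28}\le\ell^{1/2}$. Interpolating with \eqref{flat}, we get at this scale
\[
\|W^I-W^{\rf}\|_{C^1}+\|U-U^{\rf}\|_{C^1}\lesssim\ell^{1/7}\le\kappa^{-3}.
\]
Together with \eqref{flat}, this shows that $\bar u=U+W^I$ satisfies (b) of Lemma \ref{wkb} for $t\le\tau$, with $\lambda=\kappa$, $X=X^{\rf}$ and $M=M^{\rf}$.

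For $t>\tau$, continue $X$ as a trajectory of $\bar u$, and let $M=D\bar u(t,X)$. Then (b) holds by \eqref{flat} alone. Since $\alpha=0$ for $t\ge\tau$, the stress in Lemma \ref{wkb} is still $R_n$, and (c) holds. So the lemma produces $W=W^I+w$. The bounds \eqref{p3} and \eqref{p4} follow from \eqref{ind}, \eqref{wkbest} and \eqref{amp}.

At scale $r$, on the support of $R_n$, we have
\[
D(U+W)=M^{\rf}+\alpha\chi(y)\,b\otimes\xi\cos\theta+O(\kappa^{-1/2}).
\]
Also $dx=dy$, $\int\chi\cos\theta\,dy=O(\kappa^{-1})$, $\int\chi^2\cos2\theta\,dy=O(\kappa^{-1})$ and $a\ge e^{-3L}$. Returning to the original variables, we find
\[
2\int R_n:D(U+W)\,dx=-r^5\kappa^{-2}|b|^2\rho'\Big((1-\rho)\int\chi^2+O(\kappa^{-1/4})\Big).
\]
Now $|b|\sim\vartheta$ with absolute constants, and $\int_0^t\rho'(1-\rho)\ge\rho(t)/2$. This gives \eqref{p5} with an absolute constant $\mathsf c_1$.

\texttt{Step 5}: Norms of the data. Write $c_{I+1}=\vartheta$. We have $\|Dw^i\|_\infty\lesssim|c_i|$. On the supports of all later packets, $Dw^i$ equals its value $b_0\otimes\xi_0$ at $x_n$, up to $O(k^{-9})$. So at each point $Dw_n$ equals some $M_i(0)-M_0(0)$, up to $O(\max|c_l|+Ik^{-9})$. Proposition \ref{deform}(1),(2) give the first bound in \eqref{p1}.

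Let $\Lambda_i$ be the wavelength of $w^i$, namely $r_i/k$ or $r/\kappa$. Then $\|w^i\|_\infty\lesssim|c_i|\Lambda_i$ and $\|D^2w^i\|_\infty\lesssim|c_i|/\Lambda_i$. Hence
\[
2^j\|\Delta_jw^i\|_\infty\lesssim|c_i|\min\big(2^j\Lambda_i,(2^j\Lambda_i)^{-1}\big).
\]
The $\Lambda_i$ are lacunary, so Schur's test gives, for $1<q<\infty$,
\[
\|w_n\|_{B^1_{\infty,q}}\lesssim\Big(\sum|c_i|^q\Big)^{1/q}\lesssim\tau^{1/4}+\big(2^{-n(q-1)}\tau^{-2}\big)^{1/q}\lesssim_q\tau^{1/4}.\qedhere
\]
\end{proof}

\section{Patching}

In this section constants may depend on $u^{(g)}$ and $x_*$, but not on the integers $n_0$ and $N$ below. Choose $\rho_0>0$ so that $B(x_*,4\rho_0)$ is disjoint from $\spp u^{(g)}$, and choose a ball $B'$ disjoint from $B(x_*,4\rho_0)$. Take $\rho_1$ so large that $B(0,\rho_1-2)$ contains these three sets. Let $\mathcal G$ and $\mathcal R$ be given by Lemma \ref{stress} for $B'\subset B(0,\rho_1)$.

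Let $n_0$ be large, $T=\tau_{n_0}$, and $x_n=x_*+e_1/n$ for $n\ge n_0$. Then $2B_n\subset B(x_*,\rho_0)$, and
\begin{equation}\label{sep}
\operatorname{dist}(2B_n,B_m)\ge\tfrac12\min(m,n)^{-2},\qquad m\ne n.
\end{equation}
Choose smooth functions $0\le\varphi_n\le1$ with $\varphi_n=1$ for $t\le\tau_{n-1}$, $\varphi_n=0$ for $t\ge\tau_{n-2}$, and $|\varphi_n'|\le2^n$. The $n$-th patch releases its energy during $[\tau_{n+1},\tau_n]$. It is removed during $[\tau_{n-1},\tau_{n-2}]$, and it is not followed after that.

The \emph{$N$-th system} has unknowns $W_g,W_{n_0},\dots,W_N$, with vorticities $\omega_g,\omega_{n_0},\dots,\omega_N$. Put
\[
v^N=W_g+\sum_{n=n_0}^N\varphi_nW_n,\qquad U_n=v^N-\varphi_nW_n,\qquad U_g=v^N-W_g.
\]
We require that
\begin{itemize}
\item $W_n$ solves \eqref{ext} with $U=U_n$, $f=-\dv R_n$ and data $w_n$;
\item $W_g$ solves \eqref{ext} with $U=U_g$, $f=f_g:=-\sum_n\varphi_n'\mathcal GW_n$ and data $u^{(g)}$.
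\end{itemize}
The force $f_g$ passes the momentum and angular momentum of a removed patch to the background.

In vorticity form this is a finite system of transport equations, coupled through the Biot--Savart law and finitely many moments. The energy method gives a unique local $H^\infty$ solution. It continues as long as the vorticities stay in $B(0,\rho_1)$ and the Lipschitz norms of the unknowns are integrable in time.

\begin{lem}[Patching lemma]\label{patch}
If $n_0$ is large, one can choose $(w_n,R_n,\mathcal E_n)$, $n\ge n_0$, as in Proposition \ref{local}, so that the following holds for every $N\ge n_0-1$. The $N$-th system has a solution on $[0,T]$. Each $W_n$ satisfies \eqref{p3}--\eqref{p5} with $U=U_n$, and for every $s$,
\begin{equation}\label{unif}
\|W_g\|_{H^s}+\|U_n\|_{C^s(2B_n)}\lesssim_s1.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{patch}]
We use induction on $N$. For each $N$ we use a continuity argument, based on the bounds
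\begin{equation}\label{boot}
\begin{gathered}
\spp\omega_n\subset B_n,\qquad\|W_n\|_2\le2\ell_n^{5/2},\qquad\|DW_n\|_2+\|W_n\|_\infty\le2\ell_n,\\
\|DW_n(t)\|_\infty\le2^{n+1}\quad\text{for }t\le\tau_{n+1},\\
\spp\omega_g\subset B(0,\rho_1)\setminus B(x_*,2\rho_0),\qquad\|W_g\|_{H^3}\le\|u^{(g)}\|_{H^3}+2.
\end{gathered}
\end{equation}

\texttt{Step 1}: Consequences of \eqref{boot}. The field $U_g$ is harmonic outside $B(x_*,\rho_0)$ and bounded in $L^2$. So all its derivatives are bounded on $\spp\omega_g$. Also $\|f_g\|_{H^s}\lesssim_s1$. Estimating $W_g$ in $L^2$ and $\omega_g$ in $H^{s-1}$, we get
\[
\frac d{dt}\|W_g\|_{H^s}\lesssim_s1+\|W_g\|_{H^s}.
\]
Since $T$ is small and the velocities are bounded, this strictly improves the last line of \eqref{boot}. It also gives the first bound in \eqref{unif}.

The field $W_m$ is harmonic outside $B_m$. By \eqref{sep},
\begin{equation}\label{far}
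\|W_m\|_{C^s(2B_n)}\lesssim_sm^{2s+3}\|W_m\|_2,\qquad m\ne n.
\end{equation}
Summing over $m$ gives the second bound in \eqref{unif}.

For a divergence-free field $U$ on $2B_n$, define its cut-off
\[
\widehat U=\curl\Big(\chi\big(\tfrac12n^3(x-x_n)\big)\int_0^1\lambda\,U(x_n+\lambda(x-x_n))\,d\lambda\times(x-x_n)\Big).
\]
Then $\widehat U=U$ on $B_n$, and $\|\widehat U\|_{H^s}\lesssim_sn^{3s}\|U\|_{C^{s+1}(2B_n)}$. So $\widehat U_n\in\mathcal U_n$. By \eqref{ext2}, $W_n$ also solves \eqref{ext} with $U=\widehat U_n$.

\texttt{Step 2}: Choice of the $n$-th patch. For $N=n_0-1$ there are no patches, and Step 1 proves the lemma. Suppose that the lemma and \eqref{boot} hold for $N=n-1$. On $[0,\tau_n]$ all forces in that system vanish and all $\varphi_m$ equal one. Thus $v^{n-1}$ is a smooth solution of the Euler equation there, with $\|Dv^{n-1}\|_\infty\lesssim2^n$.

On this interval \eqref{ext2} gives $\|\partial_tW_m\|_2\lesssim\ell_m$ and $\|\partial_tW_g\|_2\lesssim1$. The initial data vanish on $2B_n$. Applying the interior estimate \eqref{far} to $W_m(t)-W_m(0)$, and similarly to $W_g(t)-W_g(0)$, we get $|Dv^{n-1}|\lesssim\tau_n$ on $B_n$.

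So the cut-off $U_n^{\rf}$ of $v^{n-1}$ near $B_n$ satisfies the hypotheses of Proposition \ref{local}. That proposition defines $(w_n,R_n,\mathcal E_n)$.

\texttt{Step 3}: Closing the argument. Suppose that the $N$-th system satisfies \eqref{boot} on $[0,t_1]$. Fix $n\le N$ and consider $t\le\min(t_1,\tau_n)$. Write $v^N=V+Z$, where
\[
V=W_g+\sum_{m<n}W_m,\qquad Z=\sum_{m\ge n}\varphi_mW_m.
\]
Summing \eqref{ext2} gives
\[
\partial_tV+(V\cdot\nabla)V+\nabla p=f_g-(\curl V)\times Z,\qquad V(0)=v^{n-1}(0).
\]
Only indices $m\ge n+2$ contribute to $f_g$ at these times. So the right side is $O(2^n\ell_n^{5/2})$ in $L^2$, and therefore
\[
\|V-v^{n-1}\|_2\le e^{C2^n}\ell_n^{5/2}.
\]
The same bound holds for $U_n-v^{n-1}$, which is harmonic in $B(x_n,\frac12n^{-2})$. Hence
\[
\|\widehat U_n-U_n^{\rf}\|_{H^{s_*}}\le n^Ce^{C2^n}\ell_n^{5/2}\le\ell_n^2.
\]
This is \eqref{near}. By uniqueness, $W_n$ is the solution described in Proposition \ref{local}, so it satisfies \eqref{p3}--\eqref{p5}. These bounds strictly improve the first two lines of \eqref{boot}. They also bound $\int\|DW_n\|_\infty\,dt$. So the solution extends to $[0,T]$.
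\end{proof}

\begin{prop}[A subsolution with an energy deficit]\label{sub}
Let $u_0=u^{(g)}+\sum_{n\ge n_0}w_n$. There is a solution $(v,R)$ of \eqref{ER}, smooth for $t>0$, with
\[
v\in C([0,T];L^2\cap L^\infty),\quad R\in C([0,T];L^1\cap L^\infty),\quad v(0)=u_0,\quad R(0)=0,
\]
such that $\|v(t)\|_2^2+4\|R(t)\|_1<\|u_0\|_2^2$ for $0<t\le T$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{sub}]
Consider the $N$-th system. We have $U_n+W_n=v^N+(1-\varphi_n)W_n$. So \eqref{ext2} gives, modulo gradients,
\[
\partial_tv^N+\curl v^N\times v^N=\sum_n\Big(\varphi_n'(W_n-\mathcal GW_n)-\varphi_n(1-\varphi_n)\,\omega_n\times W_n-\dv R_n\Big).
\]
By Lemma \ref{stress}, $v^N$ solves \eqref{ER} with the stress
\[
R^N=\sum_{n=n_0}^N(R_n+Q_n),\qquad Q_n=\varphi_n(1-\varphi_n)W_n\otimes W_n-\varphi_n'\mathcal RW_n.
\]
In particular $\frac d{dt}\|v^N\|_2^2=2\int R^N:Dv^N\,dx$. Also $\|v^N(0)\|_2\le\|u_0\|_2$, because the supports of the data are disjoint.

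The stress $Q_n$ vanishes outside the time interval $[\tau_{n-1},\tau_{n-2}]$, and $\|Q_n\|_{L^1\cap L^\infty}\lesssim2^n\ell_n$. On that interval only patches with $m\le n$ are present, so $\int\|Dv^N\|_\infty\,dt\lesssim A^{n+2}$ there. Hence
\begin{equation}\label{kill}
4\sup_t\|Q_n\|_1+2\int_0^T\!\!\int|Q_n:Dv^N|\,dx\,dt\le\ell_n^{1/2}.
\end{equation}
On the support of $R_n$ we have $v^N=U_n+W_n$, so \eqref{p5} controls the work done by $R_n$.

Let $n_0\le n<N$ and $t\in[\tau_{n+1},\tau_n]$. Up to time $t$, only the $Q_m$ with $m\ge n+2$ have acted. By \eqref{p5}, \eqref{kill} and \eqref{p2},
\begin{align}
\|v^N(t)\|_2^2+4\|R^N(t)\|_1
&\le\|u_0\|_2^2-\mathcal E_{n+1}(\tau_{n+1})-\mathcal E_n(t)+4\|R_n(t)\|_1+\sum_{m\ge n+2}\ell_m^{1/2}\notag\\
&\le\|u_0\|_2^2-\tfrac14\ell_{n+1}^6.\label{deficit}
\end{align}

It remains to let $N\to\infty$. Fix $n$ and $s$. By \eqref{Hs} with $U=\widehat U_n$, together with \eqref{p4} and \eqref{unif}, the field $W_n$ is bounded in $H^s$ uniformly in $N$. By \eqref{ext2}, so is $\partial_tW_n$. The same holds for $W_g$ and $\partial_tW_g$. Along a subsequence, all these fields converge in $C_tH^s_{\rm loc}$ for every $s$. The limits are Lipschitz in time with values in $H^s$.

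Define $v$ and $R$ from the limits by the same formulas. For $t$ bounded away from zero only finitely many patches are present. So $(v,R)$ solves \eqref{ER}, and the equations show that it is smooth for $t>0$. By \eqref{p2}, \eqref{p3} and the bound on $Q_n$, the series for $v$ and $R$ converge uniformly on $[0,T]$, in $L^2\cap L^\infty$ and in $L^1\cap L^\infty$ respectively. This gives continuity in time and the initial values. Finally, \eqref{deficit} passes to the limit by Fatou's lemma.
\end{proof}

\section{Proof of Theorem \ref{thm2} and proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $m_\delta$ be a standard mollifier supported in $B(0,\delta)$, with $\delta<1/10$. Put $U_\delta=m_\delta*U$ and $\Gamma(t)=\|U(t)\|_{\LL}\log(1/\delta)$. Then $U_\delta$ solves \eqref{ER} with the stress
\[
R_\delta(x)=\int m_\delta(h)\,\big(U(x-h)-U_\delta(x)\big)^{\otimes2}\,dh.
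\]
The derivative of $R_\delta$ is given by the same formula with $\nabla m_\delta$ in place of $m_\delta$. Set
\[
G(t)=\sup_{|h|\le\delta}\|U(t,\cdot-h)-U_\delta(t)\|_2.
\]
Then $\|DU_\delta\|_\infty\lesssim\Gamma$ and $\|\dv R_\delta\|_2\lesssim\Gamma G$.

Let $u$ be an admissible weak solution, with any initial value. The field $U_\delta$ is Lipschitz in time with values in $H^3$, so it can be used as a test function for $u$. Expanding $\|u-U_\delta\|_2^2$ and using admissibility, we get
\begin{equation}\label{rel}
\|(u-U_\delta)(t)\|_2^2\le\|(u-U_\delta)(0)\|_2^2+C\int_0^t\Gamma\,\big(\|u-U_\delta\|_2^2+G^2\big)\,dt'.
\end{equation}
First apply \eqref{rel} to the translates $u=U(t,\cdot-h)$, $|h|\le\delta$. Since $u_0\in H^1$, Gronwall's inequality gives $G^2\lesssim\delta^2\exp(C\int_0^t\Gamma)$. Then apply \eqref{rel} to any admissible $u$ with $u(0)=u_0$. We obtain
\[
\|(u-U_\delta)(t)\|_2^2\lesssim\delta^{\,2-C\int_0^t\|U\|_{\LL}\,dt'}.
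\]
Letting $\delta\to0$ shows that $u=U$ as long as $C\int_0^t\|U\|_{\LL}\,dt'<2$.

In case (1), the Yudovich solution \cite{Yu,MB} conserves energy and is bounded in $H^1$ and in $\LL$ for all time. So the argument can be repeated with a fixed time step. In case (2), the solution of \cite{PP} is Lipschitz in space for a short time, and it has finite and constant energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $u^{(p)}=\sum_{n\ge n_0}w_n$, with $w_n$ from Lemma \ref{patch}. The supports of the $w_n$ accumulate only at $x_*$, and $\sum\tau_n^{1/4}<\infty$. So (1) follows from \eqref{p1} once $n_0$ is large.

Let $(v,R)$ be given by Proposition \ref{sub}, and put
\[
\delta(t)=\|u_0\|_2^2-\|v(t)\|_2^2-4\|R(t)\|_1.
\]
This function is continuous, and it is positive for $t>0$. For $z\in\R^3$ define
\[
e_z(t,x)=|v|^2+4|R|+\delta(t)\,\pi^{-3/2}e^{-|x-z|^2}.
\]
Theorem \ref{DLS} gives a weak solution $u^z$ with $u^z(0)=u_0$ and $|u^z(t)|^2=e_z(t)$ for every $0<t<T$. It is bounded, and $\|u^z(t)\|_2=\|u_0\|_2$ on $[0,T)$. Weak continuity and constancy of the norm give $u^z\in C([0,T);L^2)$. If $z\ne z'$, then $|u^z(t)|\ne|u^{z'}(t)|$ for every $t\in(0,T)$. Replacing $T$ by $T/2$ proves (2).

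If (3) failed, Theorem \ref{thm2} would force all the $u^z$ to agree near $t=0$. This contradicts (2).
\end{proof}

\end{document}
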